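\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{times}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]

\def\E{\mathbb{E}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\bA{{\bf A}}
\def\bM{{\bf M}}
\def\Tr{{\rm Tr}}
\def\eps{\varepsilon}

\begin{document}

\title{The second dual group and perfect XOR games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An XOR game is perfect if entangled players can win it with certainty. For at most three players the classical bias of a perfect game is known to be bounded away from zero. We show that this fails for four or more players: there are perfect four-player games with questions of $O(N)$ bits and classical bias at most $2^{-cN}$. This answers a question of Bannink, Bri\"et, Buhrman, Labib and Lee. It also gives a four-party promise problem which can be solved with three bits of communication using entanglement, and which needs linear communication without it. Our method is quadratic Fourier analysis, phrased on ultraproducts. It turns the existence of a good classical strategy into an equation in a second dual group, and we construct modules for which the equation has no solution.
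\end{abstract}

\tableofcontents

\section{Introduction}

This paper applies higher order Fourier analysis to a problem about entanglement. In \cite{Sz} Szegedy studies a sequence of finite Abelian groups through its ultraproduct. There the characters of a given order, taken modulo functions of lower order, make up a dual group, and different elements of this group are orthogonal. The presence of a correlation thus becomes an exact equation in a group. Theorem \ref{criterion} is a similar statement for characters of order two. We need it on an exponential scale, and we prove it from the inverse theorem for the $U^3$ norm.

In a $k$-player {\bf XOR game} a referee draws $x=(x_1,\dots,x_k)$ from a known distribution on a product of finite sets and gives the question $x_j$ to player $j$. Each player answers with a sign, without communicating. They win if the product of the answers is a prescribed sign $\eps(x)$. The {\bf classical bias} is the maximum of
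$$\E_x\,\eps(x)f_1(x_1)\cdots f_k(x_k)$$
over functions $f_j$ with values $\pm1$. Entangled players share a unit vector $\psi$ in a tensor product of $k$ finite dimensional Hilbert spaces, and player $j$ answers by measuring a Hermitian unitary $A_j(x_j)$ on the $j$-th factor. The game is {\bf perfect} if they can win with probability one, that is, if $\psi$ and the $A_j$ can be chosen so that
\begin{equation}\label{perfect}
\bigl(A_1(x_1)\otimes\dots\otimes A_k(x_k)\bigr)\psi=\eps(x)\psi
\end{equation}
for every $x$ of positive probability. Our subject is the motivating question of Bannink, Bri\"et, Buhrman, Labib and Lee \cite{BBBLL}.

\medskip
\noindent{\it Is there a fixed $k$ and a sequence of perfect $k$-player XOR games whose classical biases tend to zero?}
\medskip

For two players the answer is negative by Tsirelson's theorem and Grothendieck's inequality \cite{Ts}. For three players the ratio of the entangled bias to the classical bias is unbounded, as was shown by P\'erez-Garc\'ia, Wolf, Palazuelos, Villanueva and Junge \cite{PG} and, with better bounds, by Bri\"et and Vidick \cite{BV}. These constructions do not keep the entangled bias away from zero. Bene Watts and Helton \cite{BH} later proved that a perfect three-player game can always be won with a GHZ state, and deduced that the answer is negative for $k=3$.

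For general $k$ the ratio is bounded if the players use GHZ states or certain generalizations of them \cite{BBLV}. Free games and line games were ruled out in \cite{BBBLL}, the latter with the help of Gowers norms. In the other direction, Bene Watts, Harrow, Kanwar and Natarajan \cite{BHKN} found a perfect six-player game which cannot be won by the usual measurements on a GHZ state. We know of no earlier answer to the question for any $k\geq4$.

We prove that the answer is positive for every $k\geq4$. Together with \cite{Ts} and \cite{BH} this decides the question for every number of players.

\subsection{Outline of the results and some remarks}

The {\bf main theorem} (Theorem \ref{main}) gives an absolute constant $c>0$ and, for all large $N$, a perfect four-player XOR game with questions of $O(N)$ bits and classical bias at most $2^{-cN}$. The rate is optimal up to the value of $c$, since the classical bias is at least the probability of any single tuple of questions.

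A consequence concerns {\bf communication complexity} (Corollary \ref{comm}). There is a Boolean promise problem for four parties, each holding its own input, which is solved exactly by three classical bits of communication and shared entanglement. Without prior entanglement the communication must be linear in the input length, even if errors and quantum messages are allowed. By comparison, the separation of Buhrman, van Dam, H{\o}yer and Tapp \cite{BDHT} grows only with the number of parties.

The games are built from a finite Abelian group $M$ with an endomorphism $\Lambda$. Call a biadditive form $b:M\times M\to\mathbb{R}/\Z$ {\bf balanced} if $b(\Lambda x,y)=b(x,\Lambda y)$. Call $b$ a {\bf half} of a form $\alpha$ if
$$\alpha(x,y)=b(x,y)-b(y,x).$$
Suppose that $\alpha$ is balanced and that $\alpha(x,x)=\alpha(\Lambda x,x)=0$ for all $x$. Then $\alpha$ defines a perfect game, in which the players receive
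$$x,\qquad y,\qquad x+y,\qquad x+\Lambda y$$
together with some phases. A classical strategy has to correlate with a quadratic function of $(x,y)$.

We pass to the ultraproduct of a sequence of such groups, and we regard losses of size $2^{o(N)}$ as harmless. The {\bf second dual group} then consists of the symmetric forms modulo those which vanish on a subgroup of index $2^{o(N)}$. Theorem \ref{criterion} says that a correlation of size $2^{-o(N)}$ exists exactly when a linear equation can be solved in this group. For our games a solution yields a balanced half of $\alpha$ on a subgroup of index $2^{o(N)}$. What remains is algebra: we construct forms $\alpha$ with no such half.

An idea from \cite{Sz}, the use of commutators to isolate a single coordinate, explains where to look for examples. It shows that perfect strategies for pairwise connected $k$-player games are {\bf nilpotent} of class at most $k-2$ (Theorem \ref{nil}). So four is the first number of players for which Heisenberg groups can occur in such games. As a by-product, it is decidable whether a pairwise connected game is perfect.

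We do not compute $c$, and the forms $\alpha$ are found by a counting argument. We also leave open whether three players can have classical bias tending to zero and entangled bias bounded below by a constant smaller than one.

\subsection{The prime two}

If $M$ has odd order then every balanced alternating form has the balanced half $\alpha/2$, and the construction gives nothing. This is the familiar fact that stabilizer states in odd dimension have a classical model \cite{Gr}. Over rings in which $2$ is not invertible it is classical that an alternating form need not be the antisymmetrization of a bilinear form. We need a version of this failure which survives passing to subgroups of subexponential index.

Repeating a fixed example is not enough. If $b$ is any half of a balanced alternating form $\alpha$, then
$$\sum_i b(x_i,y_i)+\sum_{i<j}\bigl(b(x_i,y_j)+b(y_i,x_j)\bigr)$$
is a half of $\sum_i\alpha(x_i,y_i)$ on $M^n$. It is balanced on the subgroup $x_1+\dots+x_n=0$, whose index does not depend on $n$.

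Instead we use five generic alternating matrices of large size. They fit into a single form because the ring $\Z[\Lambda]$ is two dimensional, so that powers of a maximal ideal need many generators. This is what keeps the number of players at four.

\section{Quadratic Fourier analysis on ultraproducts}

\subsection{Basics and notation}

We write $\T=\mathbb{R}/\Z$ and $e(t)=e^{2\pi it}$. A complex function is {\bf $1$-bounded} if its absolute value is at most one. A {\bf form} on a finite Abelian group $A$ is a biadditive map $A\times A\to\T$. It is {\bf alternating} if it vanishes on all pairs $(x,x)$.

\begin{lemma}\label{basic}
Every alternating form has a half. Every symmetric form $\sigma$ has a {\bf primitive}, that is, a function $Q:A\to\T$ with
$$Q(x+y)=Q(x)+Q(y)+\sigma(x,y).$$
If $32A=0$ then $64Q=0$.
\end{lemma}

\begin{proof}
Write $A$ as a direct sum of cyclic groups and let $x_i$ denote the components of $x$. An alternating form $\alpha$ vanishes on each summand, so $\sum_{i<j}\alpha(x_i,y_j)$ is a half of it.

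The rule $(s,x)+(t,y)=(s+t+\sigma(x,y),x+y)$ makes $\T\times A$ an Abelian group. Since $\T$ is divisible, the projection to $A$ has a homomorphic section $x\mapsto(Q(x),x)$. Then $Q$ is a primitive. The last claim is the case $m=64$ of $Q(mx)=mQ(x)+\binom m2\sigma(x,x)$.
\end{proof}

Let $\hat A={\rm Hom}(A,\T)$, let $\hat f(\xi)=\E_xf(x)e(-\xi(x))$, and let $\partial_hf(x)=f(x+h)\overline{f(x)}$. The Gowers norms that we use are given by
$$\|f\|_{U^2}^4=\E_{x,h,h'}\partial_h\partial_{h'}f(x)=\sum_\xi|\hat f(\xi)|^4,\qquad \|f\|_{U^3}^8=\E_h\|\partial_hf\|_{U^2}^4.$$
We need two standard inequalities \cite[Chapter 11]{TV}. If $g_1,g_2$ are $1$-bounded then
\begin{equation}\label{u2}
|\E_{x,y}\,g_1(x)g_2(y)f(x+y)|\leq\max_\xi|\hat f(\xi)|\leq\|f\|_{U^2}.
\end{equation}
If $u_1,u_2,u_3$ are $1$-bounded functions of $h=(h_1,h_2,h_3)\in A^3$ and $u_j$ does not depend on $h_j$, then
\begin{equation}\label{u3}
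|\E_h\,u_1(h)u_2(h)u_3(h)f(h_1+h_2+h_3)|\leq\|f\|_{U^3}.
\end{equation}

We also quote two theorems. In both of them $X$ is a finite nonempty subset of an Abelian group, $K\geq1$, and $C$ is an absolute constant.

\medskip
\noindent{\bf Balog--Szemer\'edi--Gowers theorem} (\cite{Gow}, \cite[Section 2.5]{TV}). {\it If $x_1+x_2=x_3+x_4$ has at least $|X|^3/K$ solutions in $X$, then some $X'\subseteq X$ satisfies $|X'|\geq(2K)^{-C}|X|$ and $|X'+X'|\leq(2K)^C|X'|$.}

\medskip
\noindent{\bf Theorem of Gowers, Green, Manners and Tao} (\cite[Theorem 1.1]{GGMT}). {\it If the ambient group is annihilated by $m$ and $|X+X|\leq K|X|$, then $X$ is covered by at most $(2K)^{Cm^3}$ cosets of a subgroup of size at most $|X|$.}

\subsection{Large subgroups and the second dual group}

Fix a non-principal ultrafilter $\omega$ on the natural numbers. Let $A_N$ be finite Abelian groups with $32A_N=0$, and let $\bA$ be their ultraproduct. All subsets, functions, forms and homomorphisms on $\bA$ will be {\bf internal}. This means that they are sequences of such objects on the $A_N$, where two sequences are identified if they agree for $\omega$-almost all $N$. Averages, norms and indices are computed separately for each $N$, so they are sequences of numbers.

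\begin{definition}
A sequence of complex numbers $z_N$ with $|z_N|\leq1$ is {\bf large} if
$$\lim_\omega\frac{\log|z_N|}{N}=0,$$
where $\log0=-\infty$. A subset or subgroup of $\bA$ is {\bf large} if its density is large.
\end{definition}

A product of finitely many large sequences is large. It follows that a finite intersection of large subgroups is large. The preimage of a large subgroup under an endomorphism is also large.

We consider forms which are defined on large subgroups of $\bA$. We write $\sigma\equiv\sigma'$ if there is a large subgroup $B$ such that $\sigma$ and $\sigma'$ are defined and equal on $B\times B$. The equivalence classes form an Abelian group. Exchanging the two variables, or applying an endomorphism of $\bA$ to one of them, is well defined on classes.

\begin{definition}[Second dual group]
The {\bf second dual group} $\hat\bA_2$ is the group of classes of symmetric forms. A {\bf quadratic character} is a function $\lambda$ which vanishes outside a coset $a+B$ of a large subgroup and satisfies $\lambda(a+x)=e(Q(x))$ for $x\in B$, where $Q$ is a primitive of a symmetric form $\sigma$ on $B$. The class of $\sigma$ is the {\bf symbol} of $\lambda$.
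\end{definition}

By Lemma \ref{basic} every element of $\hat\bA_2$ is a symbol. Quadratic characters with different symbols are orthogonal, in the sense that their inner product is not large. Indeed, for a primitive $Q$ of $\sigma$, the quantity $|\E_{x\in B}e(Q(x))|^2$ is at most the density in $B$ of the subgroup $\{h:\sigma(h,\cdot)=0\}$. So $\hat\bA_2$ is the analogue, on our scale, of the second dual group of \cite{Sz}.

\subsection{Correlation with three functions}

The next lemma is the symmetry argument of Green and Tao \cite{GT} and Samorodnitsky \cite{Sam}.

\begin{lemma}[Symmetry]\label{sym}
Let $\sigma$ be a form on a finite Abelian group $B$, let $g_1,g_2,g_3$ be $1$-bounded, and let
$$\delta=|\E_{x,y\in B}\,e(\sigma(x,y))g_1(x)g_2(y)g_3(x+y)|.$$
Then $\sigma$ is symmetric on a subgroup of density at least $\delta^4$.
\end{lemma}

\begin{proof}
Let $a(x,y)=\sigma(x,y)-\sigma(y,x)$ and $B'=\{y:a(\cdot,y)=0\}$. The Cauchy--Schwarz inequality in $z=x+y$ gives
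$$\delta^2\leq\E_z\bigl|\E_x\,e(\sigma(x,z-x))g_1(x)g_2(z-x)\bigr|^2.$$
Expand the square using variables $x,x'$ and substitute $z=x+x'+w$. The right side becomes
$$\E_w\E_{x,x'}\,e(a(x,x'))u_w(x)\overline{u_w(x')},\qquad u_w(x)=e(\sigma(x,w))g_1(x)\overline{g_2(x+w)}.$$
Another application of Cauchy--Schwarz, in $w$ and $x$, gives
$$\delta^4\leq\E_{x',x''}\bigl|\E_x\,e(a(x,x'-x''))\bigr|=|B'|/|B|.$$
The form $\sigma$ is symmetric on $B'$.
\end{proof}

We will use the following {\bf restriction principle} for averages like the one in Lemma \ref{sym}. Let $B'$ be a subgroup. On some pair of cosets $x_0+B'$, $y_0+B'$ the average is at least as big in absolute value as on the whole group. Moreover, $\sigma(x_0+x,y_0+y)-\sigma(x,y)$ is a function of $x$ plus a function of $y$. So we may replace $B$ by $B'$, at the cost of changing $g_1,g_2$ and translating the remaining functions.

\subsection{Quadratic characters and the Gowers norm}

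The following lemma is the inverse theorem for the $U^3$ norm with polynomial bounds. For vector spaces it is a known consequence of the theorem of Gowers, Green, Manners and Tao. The deduction follows \cite{Gow,GT,Sam}. We include it because our groups have exponent up to $32$.

\begin{lemma}\label{inverse}
If $f$ is a $1$-bounded function on $\bA$ and $\|f\|_{U^3}$ is large, then $\E_xf(x)\overline{\lambda(x)}$ is large for some quadratic character $\lambda$.
\end{lemma}

\begin{proof}
Put $\delta=\frac12\|f\|_{U^3}^8$. By Parseval's identity $\E_h\max_\xi|\widehat{\partial_hf}(\xi)|^2\geq2\delta$. So there are a set $S$ of density at least $\delta$ and characters $\phi_h$ with $|\widehat{\partial_hf}(\phi_h)|^2\geq\delta$ for $h\in S$. Let $g_t(h)=1_S(h)e(-\phi_h(t))$. Expanding the squares and using (\ref{u2}) we get
$$\delta^2\leq\E_h1_S(h)|\widehat{\partial_hf}(\phi_h)|^2
=\E_t\E_{x,h}\,g_t(h)\,\partial_tf(x+h)\,\overline{\partial_tf(x)}\leq\E_t\|g_t\|_{U^2}.$$
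Hence $\E_t\|g_t\|_{U^2}^4\geq\delta^8$. This average is $|\bA|^{-3}$ times the number of additive quadruples in the graph $X=\{(h,\phi_h):h\in S\}$.

Apply the two quoted theorems to $X$, for each $N$. We obtain a subgroup $H\subseteq\bA\times\hat\bA$ with $|H|\leq|\bA|$, and a large set $S'\subseteq S$ whose graph lies in one coset of $H$. The projection $B_1$ of $H$ to $\bA$ has at least $|S'|$ elements, so it is large. The group $Y=\{\xi:(0,\xi)\in H\}$ has $|H|/|B_1|\leq|\bA|/|S'|$ elements, so its annihilator $B_2\subseteq\bA$ is large. On $B=B_1\cap B_2$ we define a form by
$$\sigma(h,x)=\xi(x)\quad\mbox{for any $\xi$ with $(h,\xi)\in H$}.$$
This does not depend on the choice of $\xi$, since $x\in B_2$.

Choose $h_0\in S'$ such that $S''=(S'-h_0)\cap B$ is large. For $h\in S''$ and $x\in B$ we have $\phi_{h_0+h}(x)=\phi_{h_0}(x)+\sigma(h,x)$. Splitting the Fourier coefficient of $\partial_{h_0+h}f$ over the cosets of $B$ gives
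$$\delta^{1/2}\leq\E_{a\in\bA}\bigl|\E_{x\in B}\,f(a+h_0+h+x)\overline{f(a+x)}\,e(-\phi_{h_0}(x)-\sigma(h,x))\bigr|$$
for every $h\in S''$. We average over $h$, fix a suitable $a$, and absorb the absolute value into a function of $h$. It follows that
\begin{equation}\label{three}
\E_{h,x\in B}\,e(-\sigma(h,x))g_1(h)g_2(x)f(a'+h+x)
\end{equation}
is large for some $a'$ and some $1$-bounded $g_1,g_2$.

By Lemma \ref{sym} and the restriction principle we may assume that $\sigma$ is symmetric on $B$. Let $Q$ be a primitive of $\sigma$ and substitute $-\sigma(h,x)=Q(h)+Q(x)-Q(h+x)$ in (\ref{three}). By (\ref{u2}) the function $z\mapsto f(a'+z)e(-Q(z))$ on $B$ has a large Fourier coefficient, say at $\xi$. Since $Q+\xi$ is again a primitive of $\sigma$ and $B$ is large, the function $\lambda(a'+z)=1_B(z)e(Q(z)+\xi(z))$ has the required property.
\end{proof}

\subsection{Characterization of the correlating forms}

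Let $\Lambda$ be an endomorphism of $\bA$ such that $\Lambda$ and $\Lambda-1$ are invertible. For a form $\kappa$ on $\bA$ let
$$T_\kappa(f_1,f_2,f_3,f_4)=\E_{x,y}\,e(\kappa(x,y))f_1(x)f_2(y)f_3(x+y)f_4(x+\Lambda y).$$

\begin{theorem}\label{criterion}
The following are equivalent.
\begin{enumerate}
\item $T_\kappa(f_1,f_2,f_3,f_4)$ is large for some $1$-bounded functions $f_1,f_2,f_3,f_4$.
\item There are $\sigma_3,\sigma_4\in\hat\bA_2$ with
\begin{equation}\label{dual}
\kappa(x,y)+\sigma_3(x,y)+\sigma_4(x,\Lambda y)\equiv0.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Assume the first statement. We claim that
\begin{equation}\label{control}
|T_\kappa(f_1,f_2,f_3,g)|\leq\|g\|_{U^3}
\end{equation}
for every $g$. Replace $(x,y)$ by $(x+h_2+h_3,\,y+h_1-h_3)$ and average over $h_1,h_2,h_3$. For $j\leq3$ the argument of $f_j$ does not involve $h_j$. The phase expands into terms involving at most two of the $h_j$. The argument of $g$ becomes $x+\Lambda y+\Lambda h_1+h_2+(1-\Lambda)h_3$. Since $\Lambda$ and $1-\Lambda$ are invertible, (\ref{u3}) applies for each fixed $x,y$ and gives (\ref{control}).

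Next we replace $f_4$ by a quadratic character. For this we use the dual function, a device called stashing in \cite{Man}. Let
$$F(z)=\E_y\,e(\kappa(z-\Lambda y,y))f_1(z-\Lambda y)f_2(y)f_3(z-\Lambda y+y).$$
Then $F$ is $1$-bounded and $T_\kappa(f_1,f_2,f_3,g)=\E_zF(z)g(z)$ for every $g$. Therefore
$$|T_\kappa(f_1,f_2,f_3,f_4)|^2\leq\E_z|F(z)|^2=T_\kappa(f_1,f_2,f_3,\overline F)\leq\|\overline F\|_{U^3}.$$
Lemma \ref{inverse}, applied to $\overline F$, gives a quadratic character $\lambda$ for which $T_\kappa(f_1,f_2,f_3,\lambda)$ is large. Let $a+B$ be its support and let $\sigma_4$ be its symmetric form on $B$.

Restrict $x$ and $y$ to cosets $x_0+B'$, $y_0+B'$ of the large subgroup $B'=B\cap\Lambda^{-1}B$, so that the average stays large. On these cosets the argument of $\lambda$ stays in one coset of $B$, which must be $a+B$. Hence, for $x,y\in B'$, the value $\lambda(x_0+\Lambda y_0+x+\Lambda y)$ is the product of $e(\sigma_4(x,\Lambda y))$, a unimodular function of $x$ and a unimodular function of $y$. Lemma \ref{sym} now shows that $\kappa(x,y)+\sigma_4(x,\Lambda y)$ is symmetric on a large subgroup. We take $\sigma_3$ to be its negative.

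Conversely, assume the second statement and let $Q_3,Q_4$ be primitives of symmetric forms representing $\sigma_3,\sigma_4$. Choose a large subgroup $B$ such that (\ref{dual}) holds on $B\times B$, the function $Q_3$ is defined on $B$, and $Q_4$ is defined on $B+\Lambda B$. Put $f_3=e(Q_3)$ and $f_4=e(Q_4)$, extended by zero, and put
$$f_1(x)=1_B(x)e(-Q_3(x)-Q_4(x)),\qquad f_2(y)=1_B(y)e(-Q_3(y)-Q_4(\Lambda y)).$$
The expression averaged in $T_\kappa$ is then $1_B(x)1_B(y)$.
\end{proof}

\section{Perfect XOR games}

\subsection{Statement of the main theorem}

\begin{theorem}[Main Theorem]\label{main}
There is $c>0$ such that for every sufficiently large $N$ there is a four-player XOR game with the following properties.
\begin{enumerate}
\item Each player has at most $2^{30N+6}$ questions.
\item The game is perfect, with Hilbert spaces of dimension at most $2^{30N+1}$.
\item For all $1$-bounded complex functions $f_1,f_2,f_3,f_4$ of the questions,
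$$|\E_x\,\eps(x)f_1(x_1)f_2(x_2)f_3(x_3)f_4(x_4)|\leq2^{-cN}.$$
\end{enumerate}
\end{theorem}

Adding players who have only one question gives the same result for every $k\geq4$.

In the next statement party $j$ holds $x_j$, and it is promised that $x$ has positive probability in the game. In a quantum protocol the parties exchange qubits according to a fixed schedule, and one of them announces the result. They may use shared randomness. Such protocols simulate classical randomized protocols at the cost of a constant factor.

\begin{corollary}\label{comm}
For the games of Theorem \ref{main}, four parties with shared entanglement can compute $\eps(x)$ exactly with three bits of classical communication. Without prior entanglement, every quantum protocol that computes $\eps(x)$ with probability at least $2/3$ uses at least $cN/2-1$ qubits.
\end{corollary}

\begin{proof}
With entanglement the parties play the game, and three of them send their answers to the fourth.

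For the lower bound we use the decomposition of Yao and Kremer \cite{Kr}. Suppose that $\ell$ qubits are sent. Fix the shared randomness and make all local operations unitary. Sending a qubit is the sum, over $m\in\{0,1\}$, of the operation in which the sender applies $\langle m|$ and the receiver appends $|m\rangle$. So the final state is a sum of $2^\ell$ product vectors, whose $j$-th factors depend only on $x_j$ and have norm at most one. The expected output is therefore a sum of $4^\ell$ products $\prod_jf_j(x_j)$ of $1$-bounded functions. Its correlation with $\eps$ is at most $4^\ell2^{-cN}$. Averaging over the shared randomness gives $1/3\leq4^\ell2^{-cN}$.
\end{proof}

\subsection{Perfect strategies are nilpotent}

This subsection explains the shape of our games. It is not needed for the proof of Theorem \ref{main}.

Let $X_j$ be the set of questions of player $j$. A game is {\bf pairwise connected} if for all $i\neq j$ the pairs $(x_i,x_j)$ of positive probability form a connected bipartite graph on $X_i\sqcup X_j$. In a {\bf commuting operator strategy} all the $A_j(x_j)$ act on one Hilbert space, possibly infinite dimensional. The operators of different players are required to commute, and their product replaces the tensor product in (\ref{perfect}). We may assume that $\psi$ is a cyclic vector.

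\begin{theorem}\label{nil}
Let $k\geq3$ and consider pairwise connected $k$-player XOR games. In a perfect commuting operator strategy, the products $A_j(x)A_j(x')$ with $x,x'\in X_j$ generate a nilpotent group of class at most $k-2$. If a game has such a strategy, then it is perfect. It is decidable whether this is the case.
\end{theorem}

The proof uses the formulation by subgroup membership from \cite{BH}. The commutator step is the argument by which isometric extensions are shown to be Abelian in \cite{Sz}, following \cite{HK}. It is also known in the theory of subdirect products \cite{BHMS}.

\begin{proof}
Let $G_j$ be the free product of groups of order two indexed by $X_j$, and let $G_j^+$ be its subgroup of words of even length. Let $H$ be the subgroup of $G=G_1\times\dots\times G_k\times\{\pm1\}$ generated by the tuples $(x_1,\dots,x_k,\eps(x))$ with $x$ of positive probability. Put $z=(1,\dots,1,-1)$. A perfect commuting operator strategy is a unitary representation of $G$ in which $z$ acts as $-I$ and $H$ fixes $\psi$. Its existence implies $z\notin H$.

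Let $j\neq1$. If $x,x'\in X_1$ have a common neighbour in $X_j$, then a product of two generators of $H$ has first coordinate $xx'$ and trivial $j$-th coordinate. By connectedness these words $xx'$ generate $G_1^+$. So for any $g_2,\dots,g_k\in G_1^+$ we can find $h_2,\dots,h_k\in H$ such that $h_j$ has first coordinate $g_j$ and trivial $j$-th coordinate. Their iterated commutator is
$$[h_2,\dots,h_k]=([g_2,\dots,g_k],1,\dots,1).$$
Thus $H$ contains the term $\gamma_{k-1}(G_1^+)$ of the lower central series, and likewise for the other players. The product $\Delta$ of these groups is normal in $G$ and fixes the cyclic vector $\psi$. So it acts trivially, which is the first claim.

Now suppose only that $z\notin H$. The group $G/\Delta$ is finitely generated and virtually nilpotent. By Mal'cev's theorem \cite{Mal}, every subgroup of such a group is an intersection of subgroups of finite index. Hence $z\notin HK$ for some normal subgroup $K$ of finite index in $G$. Let $\bar G_j=G_j/(K\cap G_j)$. The image $\bar H$ of $H$ in $\prod_j\bar G_j\times\{\pm1\}$ does not contain $z$, so
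$$\sum_{(h_1,\dots,h_k,\eps)\in\bar H}\eps\,|h_1,\dots,h_k\rangle$$
is a nonzero vector in $\bigotimes_j\ell^2(\bar G_j)$. After normalization it satisfies (\ref{perfect}) for the left regular representations. This proves the second claim.

Finally, search in parallel for an expression of $z$ in the generators of $H$, and for finite quotients $\bar G_j$ with $z\notin\bar H$. Exactly one of the two searches ends.
\end{proof}

\subsection{Forms without balanced halves}

From now on $\Lambda$ is an indeterminate and
$$\tau=\Lambda^2+\Lambda+1,\qquad R=\Z[\Lambda]/(2,\tau)^5.$$
The ring $R$ is local, with maximal ideal $\mathfrak m=(2,\tau)$ and residue field $\F_4$. We denote reduction modulo $\mathfrak m$ by a bar. Both $\Lambda$ and $\Lambda-1$ are units in $R$, and $32R=0$.

The ring $\Z[\Lambda]$ is a free module with basis $1,\Lambda$ over the polynomial ring $\Z[\tau]$. It follows that for $i\leq4$ the monomials of degree $i$ in $2$ and $\tau$ form an $\F_4$-basis of $\mathfrak m^i/\mathfrak m^{i+1}$. So $|R|=4^{15}=2^{30}$, and $\mathfrak m^4$ is a vector space over $\F_4$ with basis
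$$m_l=2^{4-l}\tau^l\qquad(0\leq l\leq4).$$

\begin{lemma}[Generic forms]\label{generic}
For $N\geq14$ there are alternating $\F_4$-bilinear maps $W_0,\dots,W_4:\F_4^N\times\F_4^N\to\F_4$ with the following property. There is no linear map $D:\F_4^N\to\F_4^N$ and subspace $U$ of codimension at most $N/100$ such that
\begin{equation}\label{deriv}
W_l(u,u')+W_l(Du,u')+W_l(u,Du')=0
\end{equation}
for all $u,u'\in U$ and all $l$.
\end{lemma}

\begin{proof}
For fixed $D$ the left side of (\ref{deriv}) defines a linear operator $W\mapsto\Phi_DW$ on the space of alternating bilinear maps. We claim that its kernel has dimension at most $N^2/4$.

Extend scalars to the algebraic closure, and let $E_\mu$ be the generalized eigenspaces of $D$. If $\Phi_DW=0$ then
$$W((D-\mu)^Nu,u')=W(u,(D+1-\mu)^Nu').$$
The left side vanishes for $u\in E_\mu$, and $D+1-\mu$ is invertible on $E_\nu$ unless $\nu=\mu+1$. So $W(E_\mu,E_\nu)=0$ unless $\nu=\mu+1$. In characteristic two the map $\mu\mapsto\mu+1$ is an involution without fixed points. Choose one element from each of its orbits. Let $E$ be the sum of the corresponding $E_\mu$, and let $E'$ be the sum of the others. Then $W$ vanishes on $E\times E$ and on $E'\times E'$, so it is determined by its restriction to $E\times E'$. Since $\dim E\cdot\dim E'\leq N^2/4$, the claim follows.

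Now fix $U$ as well. The alternating maps vanishing on $U\times U$ form a space of dimension at most $N^2/100$. So the solutions $W$ of (\ref{deriv}) form a space of dimension at most $0.26N^2$. There are at most $4^{1.01N^2}$ pairs $(D,U)$, since $U$ is the kernel of a matrix with $\lfloor N/100\rfloor$ rows. Hence at most
$$4^{1.01N^2+5\cdot0.26N^2}=4^{2.31N^2}$$
tuples $(W_0,\dots,W_4)$ fail to have the property. The total number of tuples is $4^{2.5N(N-1)}$, which is bigger for $N\geq14$.
\end{proof}

Fix such $W_0,\dots,W_4$. Let $e_1,\dots,e_N$ be the standard basis of $\F_4^N$ and let $\Tr:\F_4\to\F_2$ be the trace. For $i<j$ choose a homomorphism of additive groups $\chi_{ij}:R\to\T$ such that
$$\chi_{ij}(m_lr)=\tfrac12\Tr\bigl(\bar r\,W_l(e_i,e_j)\bigr)\qquad(r\in R,\ 0\leq l\leq4).$$
This formula defines a character of $\mathfrak m^4$, and characters extend from subgroups. On $R^N$ let
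$$\alpha(x,y)=\sum_{i<j}\chi_{ij}(x_iy_j-x_jy_i).$$
For all $r\in R$ we have
\begin{equation}\label{balanced}
\alpha(rx,y)=\alpha(x,ry),\qquad\alpha(rx,x)=0,
\end{equation}
\begin{equation}\label{socle}
\alpha(m_lrx,y)=\tfrac12\Tr\bigl(\bar r\,W_l(\bar x,\bar y)\bigr).
\end{equation}
By (\ref{balanced}) the radical $\{y:\alpha(\cdot,y)=0\}$ is a submodule of $R^N$. Let $M=M_N$ be the quotient module. Then $|M|\leq2^{30N}$, and $\alpha$ induces a nondegenerate form on $M$, which we also denote by $\alpha$.

\begin{lemma}[No balanced half]\label{nohalf}
If $M'\subseteq M$ is a submodule of index at most $4^{N/100}$, then the restriction of $\alpha$ to $M'$ has no balanced half.
\end{lemma}

\begin{proof}
Suppose that $b$ is a balanced half. Since $\Lambda$ generates the ring $R$, we have $b(rx,y)=b(x,ry)$ for all $r\in R$. Let $P$ be the preimage of $M'$ in $R^N$, and regard $b$ also as a form on $P$. The reduction $U$ of $P$ is a subspace of $\F_4^N$ of codimension at most $N/100$. Choose $u_1,\dots,u_d\in P$ whose reductions form a basis of $U$.

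The character $b(\cdot,u_j)$ of $M'$ extends to $M$. Since $\alpha$ is nondegenerate on $M$, there is $y_j\in R^N$ with $b(x,u_j)=\alpha(x,y_j)$ for all $x\in P$. Let $D$ be a linear map of $\F_4^N$ with $D\bar u_j=\bar y_j$ for all $j$. For $t\in R$ we have
$$\alpha(tu_i,u_j)=b(tu_i,u_j)-b(u_j,tu_i)=b(tu_i,u_j)-b(tu_j,u_i)=\alpha(tu_i,y_j)-\alpha(tu_j,y_i).$$
Take $t=m_lr$ and apply (\ref{socle}). We obtain
$$\Tr\Bigl(\bar r\bigl(W_l(\bar u_i,\bar u_j)+W_l(\bar u_i,D\bar u_j)+W_l(\bar u_j,D\bar u_i)\bigr)\Bigr)=0$$
for every $\bar r\in\F_4$, so the inner sum is zero. Alternating maps are symmetric in characteristic two. Thus (\ref{deriv}) holds on a basis of $U$, and hence on $U$. This contradicts Lemma \ref{generic}.
\end{proof}

\subsection{The games and their entangled strategies}

For $v=(x,y)\in M^2$ let
$$L_1v=x,\qquad L_2v=y,\qquad L_3v=x+y,\qquad L_4v=x+\Lambda y,$$
and put
$$c_1=\Lambda-1,\qquad c_2=\Lambda-\Lambda^2,\qquad c_3=-\Lambda,\qquad c_4=1.$$
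The three sums $c_1+c_3+c_4$, $\,c_3+\Lambda c_4$ and $c_2+c_3+\Lambda^2c_4$ are zero. By (\ref{balanced}) this gives
\begin{equation}\label{isotropic}
\sum_{j=1}^4\alpha(c_jL_jv,L_jv')=0\qquad(v,v'\in M^2).
\end{equation}
Each form $\alpha(c_jx,y)$ is alternating, so by Lemma \ref{basic} it has a half $b_j$ on $M$. By (\ref{isotropic}) the form
$$s(v,v')=\sum_{j=1}^4b_j(L_jv,L_jv')$$
on $M^2$ is symmetric. Let $q$ be a primitive of $s$. It takes values in $\Theta=\frac1{64}\Z/\Z$.

\begin{definition}[The game $\mathcal G_N$]
The referee chooses $v\in M^2$ and $\eps\in\{\pm1\}$ uniformly and independently. Then the referee chooses $\theta_1,\dots,\theta_4\in\Theta$ uniformly subject to
$$e(\theta_1+\theta_2+\theta_3+\theta_4)=\eps\,e(q(v)).$$
Player $j$ receives $(L_jv,\theta_j)$. The players win if the product of their answers is $\eps$.
\end{definition}

The four questions determine $v$ and $\eps$, so this is an XOR game. Each player has $64|M|\leq2^{30N+6}$ questions. Any two of the questions are independent and uniform, so the game is pairwise connected.

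\begin{lemma}\label{win}
The game $\mathcal G_N$ is perfect, with Hilbert spaces of dimension $2|M|$.
\end{lemma}

\begin{proof}
For a question $(a,\theta)$ of player $j$ define a unitary operator on $\ell^2(M)$ by
$$V_j(a,\theta)|z\rangle=e(\theta+b_j(a,z))\,|z+a\rangle.$$
Consider the unit vector
$$\varphi=\frac1{|M|}\sum_{u\in M^2}e(q(u))\,|L_1u,L_2u,L_3u,L_4u\rangle.$$
Since $q(u)+s(v,u)=q(u+v)-q(v)$, we have
$$\Bigl(\bigotimes_{j=1}^4V_j(L_jv,\theta_j)\Bigr)\varphi=e(\theta_1+\dots+\theta_4-q(v))\,\varphi=\eps\varphi.$$
As $\eps$ is real, the adjoint operator also maps $\varphi$ to $\eps\varphi$. To get Hermitian operators we give each player one more qubit and put
$$A_j=|1\rangle\langle0|\otimes V_j+|0\rangle\langle1|\otimes V_j^*,\qquad
\psi=\frac{|0000\rangle+|1111\rangle}{\sqrt2}\otimes\varphi.$$
Each $A_j$ is Hermitian and unitary. Their tensor product maps $|0000\rangle\otimes\varphi$ to $\eps|1111\rangle\otimes\varphi$, and $|1111\rangle\otimes\varphi$ to $\eps|0000\rangle\otimes\varphi$. This is (\ref{perfect}).
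\end{proof}

\subsection{Proof of the main theorem}

It remains to prove the third property for the games $\mathcal G_N$. Let $\beta_N$ be the maximum of $|\E\,\eps\prod_jf_j(L_jv,\theta_j)|$ over $1$-bounded complex functions. Suppose that there is no $c>0$ with $\beta_N\leq2^{-cN}$ for all large $N$. Then $N^{-1}\log\beta_N$ tends to zero along an infinite set of integers $N\geq14$. Choose a non-principal ultrafilter $\omega$ containing this set, so that the sequence $\beta_N$ is large. Let $\bM$ be the ultraproduct of the modules $M_N$.

First we remove the phases. Take functions attaining $\beta_N$ and expand them as
$$f_j(a,\theta)=\sum_{n\in\Z/64\Z}f_{j,n}(a)e(n\theta).$$
The coefficients $f_{j,n}$ are $1$-bounded. Given $v$ and $\eps$, the mean of $e(n_1\theta_1+\dots+n_4\theta_4)$ is $\eps^ne(nq(v))$ if all the $n_j$ are equal to $n$, and it is zero otherwise. Averaging over $\eps$ gives
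$$\E\,\eps\prod_jf_j(L_jv,\theta_j)=\sum_{n\ {\rm odd}}\E_v\,e(nq(v))\prod_jf_{j,n}(L_jv).$$
There are $32$ terms, so for some fixed odd $n$ the corresponding term is large. Furthermore
$$q(x,y)=q(x,0)+q(0,y)+\kappa(x,y),$$
where
$$\kappa(x,y)=s\bigl((x,0),(0,y)\bigr)=b_3(x,y)+b_4(x,\Lambda y).$$
We absorb $e(nq(x,0))$ and $e(nq(0,y))$ into the first two functions. This shows that $n\kappa$ satisfies the first condition of Theorem \ref{criterion} on $\bM$.

By that theorem, equation (\ref{dual}) for $n\kappa$ has a solution in $\hat\bM_2$. All our forms are annihilated by $32$, so we can multiply the equation by an inverse of $n$ modulo $32$. We obtain $\sigma_3,\sigma_4\in\hat\bM_2$ with
$$(b_3+\sigma_3)(x,y)+(b_4+\sigma_4)(x,\Lambda y)\equiv0.$$
Put $b=b_4+\sigma_4$. Since $\sigma_4$ is symmetric and $c_4=1$, we have
\begin{equation}\label{half}
b(x,y)-b(y,x)\equiv\alpha(x,y).
\end{equation}
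Since $\sigma_3$ is symmetric and $c_3=-\Lambda$, antisymmetrizing the relation between $b_3+\sigma_3$ and $b$ gives
$$b(x,\Lambda y)-b(y,\Lambda x)\equiv\alpha(\Lambda x,y).$$
On the other hand, (\ref{half}) and (\ref{balanced}) give
$$b(x,\Lambda y)-b(\Lambda y,x)\equiv\alpha(x,\Lambda y)=\alpha(\Lambda x,y).$$
Comparing the last two relations we find that
\begin{equation}\label{bal}
b(\Lambda y,x)\equiv b(y,\Lambda x).
\end{equation}

Let $B$ be a large subgroup on which (\ref{half}) and (\ref{bal}) hold as equalities. The ring $R$ is finite and does not depend on $N$, so
$$M'=\{x:\ rx\in B\mbox{ for all }r\in R\}$$
is a large submodule of $\bM$. The form $b$ is a balanced half of $\alpha$ on $M'$. For $\omega$-almost all $N$ the index of $M'$ is at most $4^{N/100}$. This contradicts Lemma \ref{nohalf}, and Theorem \ref{main} is proved. \qed

\end{document}
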